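\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\supp}{\mathrm{supp}\,}

\begin{document}
\title[Smooth closing lemma for magnetic flows]
{Smooth closing lemma on arbitrary energy levels for magnetic flows on surfaces}
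\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liu--Ures and Li--Li recently proved the $C^\infty$ closing lemma for geodesic flows on closed surfaces. We prove it for magnetic flows, with no condition on the energy level. For a generic conformal factor and a generic magnetic field of given flux the closed orbits are dense in the level, and below Ma\~n\'e's critical value they are equidistributed. On the torus the flux is assumed to vanish. Such levels need not be of contact type. We treat them by deforming the Seiberg--Witten functional by a term which bounds the length of the orbits and is invisible to the Weyl law.
\end{abstract}
\maketitle

\section{Introduction}

The closing problem asks whether periodic orbits can be made dense by a small perturbation within a given class of systems. In the $C^\infty$ topology the answer depends on the class. It is negative for Hamiltonian flows on certain symplectic tori, by Herman \cite{Her}, and positive for Reeb flows in dimension three, by Irie \cite{Ir1}. A Riemannian metric cannot be perturbed locally in phase space, and the following was obtained only recently.

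\begin{Thm}[Liu--Ures \cite{LU}, Li--Li \cite{LL}]\label{thm:geo}
For a $C^\infty$-generic metric on a closed surface the closed geodesics are dense in the unit tangent bundle.
\end{Thm}

Li and Li also prove equidistribution, within every conformal class.

Now add a magnetic field. Let $(M,g)$ be a closed connected oriented surface with unit tangent bundle $\pi:SM\to M$ and Liouville form $\alpha$. Let $\sigma$ be a $2$-form on $M$. The \emph{magnetic flow} of $(g,\sigma)$ at energy $\frac12$ is generated by the vector field $X$ on $SM$ with
\[
\iota_X\om=0,\qquad \alpha(X)=1,\qquad\text{where }\ \om=d\alpha+\pi^*\sigma .
\]
It preserves the Liouville probability measure $\m$. Up to a constant time change, the flow at energy $s^2/2$ is the flow of $(s^2g,\sigma)$ at energy $\frac12$. So we lose nothing by fixing the energy. The closed orbits are called \emph{equidistributed} if $\m$ is a weak limit of convex combinations of invariant probability measures on closed orbits.

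\begin{Def}
The \emph{Ma\~n\'e critical value} $c(g,\sigma)\in[0,\infty]$ is the infimum of $\frac12\sup|\theta|^2$ over all primitives $\theta$ of the lift of $\sigma$ to the universal cover $\widetilde M$.
\end{Def}

Two features of geodesic flows are lost when $\sigma\neq0$. The flow is no longer reversible. More seriously, it need not be a reparametrized Reeb flow. For instance, if $\sigma$ is exact and $M$ is not the torus, no level with energy in $(0,c(g,\sigma)]$ is of contact type \cite{CMP}. Generic density and equidistribution are known for Reeb flows \cite{Ir1,Ir2}, for area-preserving maps see \cite{CPZ,EH}, and for stable hypersurfaces see \cite{CEP}. None of these results applies to a general magnetic level, and their perturbations are not magnetic. Within the magnetic class one has the Kupka--Smale theorem of Miranda \cite{Mir}. Moreover, an exact magnetic flow on a surface has infinitely many closed orbits on almost every subcritical level \cite{AMMP}.

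We show that Theorem \ref{thm:geo} holds for magnetic flows regardless of the contact property. Fix a metric $g_0$ and a $2$-form $\sigma_0$, and give
\[
\PP=C^\infty(M,(0,\infty))\times\Omega^1(M)
\]
the $C^\infty$ topology. A point $(\rho,\theta)\in\PP$ stands for the system $(g,\sigma)=(\rho^2g_0,\ \sigma_0+d\theta)$.

\begin{Thm}\label{thm:main}
If $M$ is the torus, assume that $\sigma_0$ is exact. Then the following holds for all systems in a residual subset of $\PP$.
\begin{enumerate}
\item The closed orbits of the magnetic flow are dense in $SM$.
\item If the flow has conjugate points, then the closed orbits are equidistributed.
\item The flow has conjugate points if $M$ is the sphere or the torus, or if $c(g,\sigma)\geq\frac12$.
\end{enumerate}
\end{Thm}

Applying this to $(s\rho,\theta)$ for all rational $s>0$ gives a statement about the whole phase space.

\begin{Cor}
Under the same assumption, a generic system in $\PP$ has periodic orbits dense in $TM$.
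\end{Cor}

By the Maupertuis principle one may write $\rho^2=2(k-U)$. Theorem \ref{thm:main} then describes a charge of energy $k$ on the fixed surface $(M,g_0)$, subject to a generic potential $U<k$ and a generic vector potential. Two cases remain open here: the torus with non-zero flux, and equidistribution in the absence of conjugate points.

The proof has two parts. In Sections \ref{sec:sw} and \ref{sec:def} we produce closed orbits on which a given $1$-form has positive integral. We use the Seiberg--Witten equations as introduced into dynamics by Taubes \cite{T1,T3}, see also \cite{EPT}. We also use the differential equation for min-max values from Cristofaro-Gardiner--Hutchings--Ramos \cite{CHR}, and Irie's idea of playing a Weyl law against a perturbation. Without a contact form the action does not bound the length of the solutions. We therefore add a term $\tau P$ to the functional, where $P$ vanishes on short solutions and grows like the length on long ones. Moving $\tau$ slowly absorbs every error which is at most linear in the length. In Section \ref{sec:meas} we pass from the surface to the phase space by means of fibrewise holomorphic first integrals. This rests on the wave front set argument of Bohr--Lefeuvre--Paternain \cite{BLP}. For geodesic flows, invariant measures which project to the area are studied in \cite{Han,LU,LL}, and the division into flows with and without conjugate points appears in \cite{LL}.

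\section{Min-max values in Seiberg--Witten Floer homology}\label{sec:sw}

\subsection{The functional and sign conventions}
Let $Y$ be a closed connected oriented Riemannian $3$-manifold with a spin structure and spinor bundle $\Sp$. As in \cite{KM}, Clifford multiplication satisfies $\cl(e_1)\cl(e_2)\cl(e_3)=1$. Put $\Gamma=-i\,\cl$. A real $1$-form $a$ defines the connection $\nabla=\nabla^0-ia$ and the Dirac operator $D_a=D_0+\Gamma(a)$. A spinor $\Psi$ defines the $1$-form $q(\Psi)=\langle\Gamma(\cdot)\Psi,\Psi\rangle$. We have
\begin{equation}\label{eq:weitz}
\Gamma(q(\Psi))\Psi=|\Psi|^2\Psi,\qquad D_a^2=\nabla^*\nabla+\tfrac14\mathrm{scal}-\Gamma(*da).
\end{equation}
Fix three $1$-forms $\lambda,\alpha,\beta$ and set
\[
\cs(a)=\frac12\int_Ya\wedge da,\qquad E_\eta(a)=\int_Y\eta\wedge da,\qquad E=(E_\lambda,E_\alpha,E_\beta).
\]
For $\Phi\in C_c^\infty(\R^3)$ consider the gauge invariant functional
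\[
\LL_\Phi(a,\Psi)=\cs(a)+\frac12\int_Y\langle D_a\Psi,\Psi\rangle-\Phi(E(a)).
\]
It is the Chern--Simons--Dirac functional perturbed by a cylinder function in the sense of \cite[\S11.1]{KM}. Its critical points solve
\begin{equation}\label{eq:crit}
*da+\tfrac12q(\Psi)=*d\eta,\qquad D_a\Psi=0,\qquad \eta=\p_1\Phi\,\lambda+\p_2\Phi\,\alpha+\p_3\Phi\,\beta ,
\end{equation}
where the derivatives of $\Phi$ are taken at $E(a)$. The maximum principle and \eqref{eq:weitz} give
\begin{equation}\label{eq:crude}
|\Psi|^2+|da|\leq C(1+\sup|\nabla\Phi|).
\end{equation}
The critical set is compact modulo gauge. Near each critical point it is described by a smooth function of finitely many variables. By Sard's theorem the set of critical values therefore has measure zero.

\subsection{Min-max values}
We use the following facts from Kronheimer--Mrowka \cite{KM}, with integer coefficients. Add to $\LL_\Phi$ a generic perturbation $\pp$, which can be taken arbitrarily small, both as a tame perturbation and in the supremum norm.
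\begin{itemize}
\item There is a $\mathbb Z$-graded complex $\hat C$ with homology $\widehat{HM}$. It is finitely generated in each degree, by the irreducible and the boundary-unstable reducible critical points. There is a chain map $p:\hat C\to\bar C$ to a complex generated by reducible critical points. The differential and $p$ count downward gradient flow lines, so they do not increase the functional \cite[\S22]{KM}.
\item Two perturbations are compared by counting flow lines on the cylinder, with a perturbation interpolating between them. This induces canonical isomorphisms which commute with $p_*$ \cite[\S\S23--26]{KM}.
\item For arbitrarily negative $j$ there is a class $x\in\widehat{HM}_j$ with $p_*x\neq0$. Indeed, $\overline{HM}$ is non-zero and $2$-periodic \cite[\S35.1]{KM}, and $p_*$ is onto in very negative degrees by the long exact sequence.
\end{itemize}
Fix such a class $x$ of degree $j<0$, and define $\kappa>0$ by $\kappa^2=-2\pi^2j$. Let $c(\Phi,\pp)$ be the least number such that $x$ is represented by generators on which $\LL_\Phi+\pp$ is at most that number. If the perturbation moves monotonically from $f$ to $f'$ along the cylinder, then along a flow line the functional increases by at most $\sup(f'-f)$. Hence the limit
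\[
G(\Phi):=-\lim_{\pp\to0}c(\Phi,\pp)
\]
exists, and
\begin{equation}\label{eq:lip}
\inf(\Phi'-\Phi)\leq G(\Phi')-G(\Phi)\leq\sup(\Phi'-\Phi).
\end{equation}
Since $p_*x\neq0$, we also have
\begin{equation}\label{eq:red}
G(\Phi)\leq\max\{-\LL_\Phi(a,0)\ |\ (a,0)\text{ is a critical point}\}.
\end{equation}

\begin{Def}
A \emph{carrier} of $\Phi$ is a critical point of $\LL_\Phi$ with value $-G(\Phi)$ which is a limit of generators of degree $j$ for a sequence $(\Phi_n,\pp_n)\to(\Phi,0)$.
\end{Def}

By compactness, carriers exist and form a compact set modulo gauge. Limits of carriers of $\Phi_n\to\Phi$ are carriers of $\Phi$.

\begin{Lemma}\label{lem:der}
Let $z\mapsto\Phi_z$ be a smooth path with supports in a fixed compact set. Then $G(\Phi_z)$ is locally Lipschitz in $z$. Where its derivative exists, it lies between the minimum and the maximum of $(\p_z\Phi_z)(E(a))$ over the carriers of $\Phi_z$.
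\end{Lemma}

\begin{proof}
The first claim is \eqref{eq:lip}. We work at $z=0$, and let $b$ exceed the maximum in question. Choose $\Xi\in C^\infty_c(\R^3)$ with $\Xi\geq\p_z\Phi_z|_{z=0}$, and with $\Xi\equiv b$ near the image under $E$ of the carriers of $\Phi_0$. For small $z$, the map $E$ sends the carriers of $\Phi_0+z\Xi$ into the interior of $\{\Xi=b\}$. They are therefore critical points of $\LL_{\Phi_0}$. Thus $zb-G(\Phi_0+z\Xi)$ is a continuous function with values among the critical values of $\LL_{\Phi_0}$, and so it is constant. For small $z>0$, \eqref{eq:lip} now gives
\[
G(\Phi_z)\leq G(\Phi_0+z\Xi)+O(z^2)=G(\Phi_0)+zb+O(z^2).
\]
The lower bound is symmetric.
\end{proof}

\subsection{A priori estimates}
Assume from now on that $\alpha\wedge d\lambda>0$ everywhere and that $H:=\int_Y\lambda\wedge d\lambda>0$. Set
\[
\lambda_{t,s}=\lambda+t\alpha+s\beta,\qquad\om_{t,s}=d\lambda_{t,s},\qquad H_{t,s}=\int_Y\lambda_{t,s}\wedge\om_{t,s}.
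\]
Fix $\epsilon_0>0$ such that $\alpha\wedge\om_{t,s}>0$ and $H_{t,s}\geq H/2$ for $|t|,|s|\leq\epsilon_0$. Let $X_{t,s}$ span $\ker\om_{t,s}$, with $\alpha(X_{t,s})=1$. For $\eta=r\lambda_{t,s}$ and $\Psi=\sqrt{2r}\,\psi$ the equations \eqref{eq:crit} become
\begin{equation}\label{eq:sw}
*da=r\big({*\om_{t,s}}-q(\psi)\big),\qquad D_a\psi=0 .
\end{equation}
We always take $r\geq1$ and $|t|,|s|\leq\epsilon_0$. Constants $C,c>0$ depend only on $Y,\lambda,\alpha,\beta$.

Write $*\om_{t,s}=w\,n$ with $w>0$ and $|n|=1$. Split $\Sp=\Sp_+\oplus\Sp_-$ into the eigenbundles of $\Gamma(n)$, and let $\nabla'$ be the diagonal part of $\nabla$. Put
\[
u=w-|\psi_+|^2,\qquad B=*da,\qquad L=1+\int_Y|B| .
\]
We call $L$ the \emph{length} of the solution. The components of $B$ along $n$ and orthogonal to $n$ satisfy
\begin{equation}\label{eq:B}
B_\parallel=r(u+|\psi_-|^2),\qquad|B_\perp|=2r|\psi_+||\psi_-| .
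\end{equation}
For $w\equiv1$, estimates of the following kind are due to Taubes \cite{T1,T3}. We keep the metric fixed while $\om_{t,s}$ varies, so we give the proof.

\begin{Lemma}\label{lem:est}
There is $C_0$ such that every solution of \eqref{eq:sw} satisfies the following, where $b=B_\parallel+C_0$.
\begin{enumerate}
\item $1\leq b\leq Cr$ and $r|u|+|B|+|B_\perp|^2\leq Cb$.
\item $|\nabla B|\leq Cr^{3/2}$ and $|du|\leq Cr^{1/2}$.
\item $E_\alpha(a)\geq cL-C$.
\item $|\cs(a)|\leq Cr^{2/3}L^{4/3}$.
\item $\int_Y(|\nabla'\psi_-|^2+|\psi_-|^2)\leq CL/r$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{eq:weitz} we have $\nabla^*\nabla\psi+\frac14\mathrm{scal}\,\psi+r(|\psi|^2-w\Gamma(n))\psi=0$. The maximum principle gives $|\psi|\leq C$. The tensor $\nabla-\nabla'$ is off-diagonal and independent of $a$. Pairing the equation with $\psi_+$ and with $\psi_-$, and writing $\Delta=d^*d$, we obtain
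\begin{align}
\tfrac12\Delta u+r|\psi_+|^2u&\geq|\nabla'\psi_+|^2-C(1+|\nabla'\psi_-|),\label{eq:plus}\\
\tfrac12\Delta|\psi_-|^2+|\nabla'\psi_-|^2+r\big(|\psi_+|^2+\tfrac w2\big)|\psi_-|^2&\leq Cr^{-1}(1+|\nabla'\psi_+|^2).\label{eq:minus}
\end{align}
In \eqref{eq:minus} the error $C|\psi_-|(1+|\nabla'\psi_+|)$ has been absorbed using half of $rw|\psi_-|^2$. For a large constant $C_1$, the function $v=|\psi_-|^2-C_1u/r$ therefore satisfies
\[
\tfrac12\Delta v+r|\psi_+|^2v+\tfrac12rw|\psi_-|^2\leq C/r .
\]
Consider a positive maximum of $v$. If $|\psi_+|^2\geq w/2$ there, the second term gives $v\leq C/r^2$. Otherwise $u>0$, and the third term gives $v\leq|\psi_-|^2\leq C/r^2$. Hence everywhere
\[
|\psi_-|^2\leq C_1u/r+C/r^2 .
\]
In particular $ru\geq-C$. Together with \eqref{eq:B} this proves (1).

Rescale a ball of radius $r^{-1/2}$ to unit size. The spinor and the curvature are then bounded, and elliptic regularity in a Coulomb gauge gives (2). Since $\alpha(n)\geq c$, (1) implies $\langle\alpha,B\rangle\geq cb-C\sqrt b\geq\frac c2b-C$, which gives (3).

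For (4) we may assume that $a$ is coexact. Then $|a(x)|\leq C\int|B(y)|\,d(x,y)^{-2}dy$. Splitting the integral at distance $\epsilon$ gives $|a|\leq C(r\epsilon+L\epsilon^{-2})$, and we take $\epsilon=(L/r)^{1/3}$.

Finally, integrate \eqref{eq:plus} and \eqref{eq:minus} and use $r\int|u|\leq CL$. This gives $\int|\nabla'\psi_+|^2\leq CL$, and then (5).
\end{proof}

\begin{Lemma}\label{lem:deg}
There are constants $\delta\in(0,\frac12]$ and $C$, independent of $\Phi$ and $j$, with the following property. If a carrier of $\Phi$ solves \eqref{eq:sw}, then
\[
\cs(a)\leq\kappa^2+Cr^{2-\delta}.
\]
If it is irreducible, then also $\cs(a)\geq\kappa^2-Cr^{2-\delta}$.
\end{Lemma}

\begin{proof}
We quote two results of Taubes \cite[Theorem 2 and Proposition 2.2]{T2}. There is $\delta>0$ such that, whenever $|da|\leq Cr$ and $|\nabla da|\leq Cr^{3/2}$, the complex spectral flow from $D_0$ to $D_a$ equals $\cs(a)/4\pi^2+O(r^{2-\delta})$. Moreover, $D_a$ has $O(r^{3/2})$ eigenvalues of size $O(r^{1/2})$. The hypotheses hold by Lemma \ref{lem:est}, and we may assume $\delta\leq\frac12$.

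Up to a fixed constant, the degree of an irreducible generator is minus the real spectral flow of the extended Hessian, starting from $(0,0)$ \cite[\S14.4]{KM}. At $(a,0)$ the unperturbed extended Hessian is the sum of $D_a$ and a fixed first order elliptic operator. Passing to $(a,\Psi)$ adds a symmetric endomorphism of norm $O(r^{1/2})$, so it changes the spectral flow by $O(r^{3/2})$. The Hessian of $\Phi\circ E$ has rank at most three. The terms which tend to zero along the approximating sequence contribute at most the dimension of the kernel in the limit, which is again $O(r^{3/2})$. Hence
\[
j=-\cs(a)/2\pi^2+O(r^{2-\delta})
\]
for a limit of irreducible generators. This covers all irreducible carriers. The boundary-unstable generators over a reducible critical point correspond to the negative eigenvalues of the Dirac operator, and their degrees decrease in steps of two. For limits of these generators the same formula holds with $\leq$ in place of equality.
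\end{proof}

\subsection{Solutions of bounded length}
The next statement is a version of Taubes's convergence theorem \cite{T1}. The point is that $C_*$ does not depend on the bound for the length.

\begin{Prop}\label{prop:lim}
There is a constant $C_*$ with the following property. Let $(a_k,\psi_k)$ solve \eqref{eq:sw} with $r_k\to\infty$ and $(t_k,s_k)\to(t,s)$. Suppose that the lengths are bounded and that $E_\beta(a_k)\geq C_*$. Then $X_{t,s}$ has a closed orbit $\gamma$ with $\int_\gamma\beta>0$.
\end{Prop}

\begin{proof}
Fix $\epsilon_1>0$ with $w\geq2\epsilon_1$ for all parameters. After passing to a subsequence, $da_k$ converges weakly to a closed current $T$ of finite mass. We may also assume that the sets $\{u_k\geq\epsilon_1\}$ converge in the Hausdorff sense to a compact set $Z$, which may be empty.

\medskip
{\bf Step 1}: {\em Outside $Z$ the current $T$ is a smooth form $T_0$ with $|T_0|\leq C$.}

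Take a small ball with closure disjoint from $Z$. On it choose unit sections $e_k$ of $\Sp_+$ which converge smoothly and have uniformly bounded derivatives. After a gauge transformation, $\psi_k=h_ke_k+\psi_{k,-}$ with $h_k\geq\sqrt{\epsilon_1}$. The Dirac equation reads
\[
\Gamma(a_k)e_k=-D_0e_k-\cl(d\log h_k)e_k-h_k^{-1}D_{a_k}\psi_{k,-}.
\]
By Lemma \ref{lem:est} (1) and (5), $\log h_k\to\frac12\log w$ in $L^2$ and the last term tends to $0$ in $L^2$. The real linear map $a\mapsto\Gamma(a)e_k$ is injective, so we can solve for $a_k$. Thus $a_k$ converges as a distribution to a smooth form $a_\infty$, which is given by an explicit expression in $w$ and $\lim e_k$. We put $T_0=da_\infty$. The expression for $a_\infty$ also makes sense on balls which meet $Z$.

\medskip
{\bf Step 2}: {\em $Z$ is a finite union of closed orbits.}

Let $z_k\to z$ with $u_k(z_k)\geq\epsilon_1$. Take flow box coordinates $(x_1,x_2,y)$ of uniform size, centred at $z_k$, in which $X_{t_k,s_k}=\p_y$. Orient them so that $\om_{t_k,s_k}(\p_1,\p_2)>0$. Put $b'=da_k(\p_1,\p_2)+C$. By Lemma \ref{lem:est} (1), for $C$ large we have
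\[
b'\geq cb,\qquad|\iota_{\p_y}da_k|^2\leq C|B_\perp|^2\leq Cb' .
\]
Let $\chi(x)$ be a cut-off function supported in the disc of radius $\epsilon=c\,r_k^{-1/2}$. We take it equal to $1$ on the disc of half that radius, with $|d\chi|\leq C\epsilon^{-1}\sqrt\chi$. Set $f(y)=\int\chi\,b'\,dx$. Lemma \ref{lem:est} (1) and (2) give $b'\geq cr_k$ on the disc at $y=0$, so $f(0)\geq c$. Since $da_k$ is closed, Cartan's formula and the Cauchy--Schwarz inequality give
\[
|f'|\leq\int|d\chi|\,|\iota_{\p_y}da_k|\,dx\leq C\epsilon^{-1}\int_{|x|\leq\epsilon}\sqrt{\chi b'}\,dx\leq C\sqrt f .
\]
Hence $f(y)\geq c$ for $|y|\leq c$.

In the limit, the measure $T(\p_1,\p_2)$ dominates $c\,dy$ on the orbit segment $\{x=0,\ |y|\leq c\}$ through $z$. By Step 1 this segment lies in $Z$. So $Z$ is invariant, and it has finite length because $T$ has finite mass. This proves Step 2.

\medskip
{\bf Step 3}: {\em Conclusion.}

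Since $Z$ is nowhere dense, the local forms $da_\infty$ patch to a smooth closed form $T_0$ on $Y$. The closed current $T-T_0$ has finite mass and is supported on the closed orbits $\gamma_i$ which make up $Z$. Hence $T-T_0=\sum m_i\gamma_i$ with constants $m_i$, and $m_i>0$ by Step 2. Therefore
\[
C_*\leq\lim E_\beta(a_k)=\int_Y\beta\wedge T_0+\sum m_i\int_{\gamma_i}\beta .
\]
It suffices to choose $C_*$ larger than the uniform bound for $\int\beta\wedge T_0$.
\end{proof}

\section{Closed orbits for deformations of Hamiltonian structures}\label{sec:def}

\begin{Thm}\label{thm:def}
Let $\lambda,\alpha,\beta$ be $1$-forms on a closed connected oriented $3$-manifold $Y$. Assume that
\[
\alpha\wedge d\lambda>0,\qquad\int_Y\lambda\wedge d\lambda\neq0,\qquad\int_Y\beta\wedge d\lambda>0 .
\]
Then there are $(t,s)$ arbitrarily close to $(0,0)$ for which $X_{t,s}$ has a closed orbit $\gamma$ with $\int_\gamma\beta>0$.
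\end{Thm}

Reversing the orientation and replacing $(\alpha,\beta)$ by $(-\alpha,-\beta)$ changes the sign of $\int\lambda\wedge d\lambda$. It preserves the other two assumptions and the conclusion. So we may assume $H>0$ and use Section \ref{sec:sw}. We abbreviate $H_s=H_{0,s}$, and we take $\kappa$ large.

\subsection{The deformed functional}
A reducible solution of \eqref{eq:sw} has $da=r\om_{t,s}$, and hence $\cs(a)=r^2H_{t,s}/2$. By Lemma \ref{lem:deg} there is a constant $C_2\geq2/\sqrt H$ such that
\begin{equation}\label{eq:C2}
r\leq C_2\kappa\qquad\text{for every reducible carrier which solves \eqref{eq:sw}.}
\end{equation}
Choose $C_3$ such that every reducible solution with $r\leq C_2\kappa$ has $E_\alpha\leq(C_3-1)\kappa$. Fix a smooth function $P_1$ with
\[
P_1=0\ \text{ on }(-\infty,C_3],\qquad0\leq P_1'\leq1,\qquad P_1(e)\geq e-C_3-1,
\]
and set $P(e)=\kappa P_1(e/\kappa)$. By Lemma \ref{lem:est} (3) there is a constant $N$, independent of $\kappa$, such that all solutions of \eqref{eq:sw} satisfy
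\begin{equation}\label{eq:N}
L+|E_\beta|\leq N\big(P(E_\alpha)+\kappa\big).
\end{equation}

Put $r_\sharp=\kappa^{1+\delta}$ and fix $R\geq r_\sharp$. For $1\leq r\leq R$ and $|s|,|\tau|\leq\epsilon_0$ define
\[
\Phi_{r,s,\tau}(e)=r\big(e_1+se_3+\tau P(e_2)\big)\chi(e/\Lambda),\qquad F(r,s,\tau)=\frac1rG(\Phi_{r,s,\tau}).
\]
Here $\chi\in C^\infty_c(\R^3)$ equals $1$ on the unit ball. We have $|\nabla\Phi_{r,s,\tau}|\leq Cr$ independently of $\Lambda$, so \eqref{eq:crude} gives $|E|\leq CR$ at all critical points. We fix $\Lambda$ so large that the cut-off is not seen by any of them. The critical points then solve \eqref{eq:sw} with
\[
t=\tau P'(E_\alpha),\qquad\text{so that }\ |t|\leq|\tau| .
\]
At a carrier we have $F=E_\lambda+sE_\beta+\tau P(E_\alpha)-\cs/r$. By Lemma \ref{lem:der}, $F$ is Lipschitz along every smooth path of parameters. Almost everywhere its derivative lies between the minimum and the maximum, over the carriers, of
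\begin{equation}\label{eq:F'}
\frac{\cs}{r^2}\,\dot r+E_\beta\,\dot s+P(E_\alpha)\,\dot\tau .
\end{equation}
In particular $F$ is non-decreasing in $\tau$.

If $r\leq C_2\kappa$, then $P$ vanishes near $E_\alpha$ at every reducible critical point. Such a point has $t=0$, and its value of $-\LL_{\Phi_{r,s,\tau}}/r$ is $rH_s/2$. Using \eqref{eq:red} we conclude that for $r\leq C_2\kappa$
\begin{equation}\label{eq:redF}
F(r,s,\tau)\leq rH_s/2,\qquad\text{with equality if there is a reducible carrier.}
\end{equation}

\subsection{A Weyl law}
The leading term in the following estimate does not involve $\tau$.

\begin{Prop}\label{prop:weyl}
For $\kappa$ large, $R\geq r_\sharp$, $|s|\leq\epsilon_0$ and $|\tau|\leq\epsilon_0/2$ we have
\[
\big|F(R,s,\tau)-\kappa\sqrt{2H_s}\big|\leq C\kappa^{1-\delta^2/4},
\]
with $C$ independent of $R$ and $\kappa$.
\end{Prop}

\begin{proof}
We first reach $r=r_\sharp$ with $\tau$ fixed, and then move $\tau$ together with $r$.

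\medskip
{\bf Step 1}: {\em For all $|\tau|\leq\epsilon_0$ we have $|F(r_\sharp,s,\tau)-\kappa\sqrt{2H_s}|\leq C\kappa^{1-\delta^2}$.}

Let $r_0=\kappa\sqrt{2/H_s}$, so that $1\leq r_0\leq C_2\kappa<r_\sharp$. By Lemma \ref{lem:deg} and \eqref{eq:F'} we have $\p_rF\leq\kappa^2r^{-2}+Cr^{-\delta}$. Starting from \eqref{eq:redF} at $r_0$, we get
\[
F(r_\sharp,s,\tau)\leq\frac{r_0H_s}2+\frac{\kappa^2}{r_0}+Cr_\sharp^{1-\delta}=\kappa\sqrt{2H_s}+C\kappa^{1-\delta^2}.
\]
At $r=1$ the function $\cs$ is bounded on solutions, so by Lemma \ref{lem:deg} all carriers are reducible. Let $r_1\leq r_\sharp$ be the largest $r$ with a reducible carrier. Then $r_1\leq C_2\kappa$ by \eqref{eq:C2}, and equality holds in \eqref{eq:redF} at $r_1$. For $r>r_1$ all carriers are irreducible, so $\p_rF\geq\kappa^2r^{-2}-Cr^{-\delta}$. Hence
\[
F(r_\sharp,s,\tau)\geq\frac{r_1H_s}2+\frac{\kappa^2}{r_1}-\frac{\kappa^2}{r_\sharp}-Cr_\sharp^{1-\delta}\geq\kappa\sqrt{2H_s}-C\kappa^{1-\delta^2}.
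\]

\medskip
{\bf Step 2}: {\em For $r\geq r_\sharp$ every carrier satisfies}
\begin{equation}\label{eq:lin}
\frac{|\cs|}{r^2}\leq C_4\,r^{-1-\delta/4}\big(P(E_\alpha)+\kappa\big).
\end{equation}

These carriers are irreducible by \eqref{eq:C2}. We have $\kappa^2\leq r^{2/(1+\delta)}\leq r^{2-\delta}$, so Lemma \ref{lem:deg} gives $|\cs|\leq Cr^{2-\delta}$. Interpolating with Lemma \ref{lem:est} (4) yields a bound which is linear in the length:
\[
|\cs|\leq C\big(r^{2/3}L^{4/3}\big)^{3/4}\big(r^{2-\delta}\big)^{1/4}=Cr^{1-\delta/4}L .
\]
Now apply \eqref{eq:N}.

\medskip
{\bf Step 3}: {\em Conclusion.}

Set $\tau_\pm(r)=\tau\pm4C_4\delta^{-1}r^{-\delta/4}$. For $\kappa$ large and $r\geq r_\sharp$ we have $|\tau_\pm(r)|\leq\epsilon_0$. Along these paths, the last term of \eqref{eq:F'} cancels the term $P(E_\alpha)$ in \eqref{eq:lin}. Thus
\[
\frac d{dr}F(r,s,\tau_+(r))\leq C_4\kappa\,r^{-1-\delta/4},\qquad\frac d{dr}F(r,s,\tau_-(r))\geq-C_4\kappa\,r^{-1-\delta/4}.
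\]
The integral of $\kappa r^{-1-\delta/4}$ over $[r_\sharp,\infty)$ is at most $C\kappa^{1-\delta/4}$. By monotonicity in $\tau$,
\[
F(R,s,\tau_-(R))\leq F(R,s,\tau)\leq F(R,s,\tau_+(R)).
\]
The proposition follows from Step 1, applied to $\tau_\pm(r_\sharp)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:def}}]
The derivative of $H_s$ at $s=0$ is $2\int\beta\wedge d\lambda>0$. So there is $c_0>0$ such that $\sqrt{2H_s}-\sqrt{2H_0}\geq2c_0s$ for small $s>0$. Fix such a value $s_1$, as small as we like and with $2Ns_1\leq\epsilon_0/2$. By Proposition \ref{prop:weyl} we can fix $\kappa$ so large that $c_0\kappa\geq C_*$ and
\[
F(R,s_1,-2Ns_1)-F(R,0,0)\geq c_0s_1\kappa\qquad\text{for all }R\geq r_\sharp .
\]
Apply \eqref{eq:F'} to the path $s\mapsto(R,s,-2Ns)$. For each $R$ we find $s\in[0,s_1]$ and a carrier with
\[
E_\beta-2NP(E_\alpha)\geq c_0\kappa .
\]
By \eqref{eq:N} the left hand side is at most $N\kappa-NP(E_\alpha)$. Hence $P(E_\alpha)\leq\kappa$, and therefore
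\[
L\leq2N\kappa,\qquad E_\beta\geq C_*,\qquad|t|\leq2Ns_1 .
\]
These bounds do not depend on $R$. Let $R\to\infty$ and apply Proposition \ref{prop:lim} to a subsequence.
\end{proof}

\section{Invariant measures for magnetic flows}\label{sec:meas}

\subsection{Jacobi fields}
We return to the surface $M$. Let $X_g$ be the geodesic vector field and $V$ the generator of the rotation of the fibres of $SM$. Writing $\sigma=-f\,dA$, we have $X=X_g+fV$. Along an orbit, the normal component $y$ of a Jacobi field solves
\begin{equation}\label{eq:jac}
\ddot y+\K y=0,\qquad\K(x,v)=K_g-df(iv)+f^2 .
\end{equation}
The orbit has \emph{conjugate points} if some non-zero solution has two zeros. In that case every non-zero solution changes sign, by Sturm's separation theorem. Having conjugate points is an open condition on the orbit and on the system.

The form $\om$ identifies $T(SM)/\R X$ with the covectors which annihilate $X$. If $\xi(t)$ is such a covector, transported by the flow, then $y(t)=\xi(t)(V)$ solves \eqref{eq:jac}. This correspondence is an isomorphism, and up to sign it takes $\om$ to the Wronskian.

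If no orbit has conjugate points, then $\int(\dot y^2-\K y^2)\,dt\geq0$ for all compactly supported $y$. Taking long cut-off functions for $y$ and averaging over $\m$ gives Hopf's inequality
\begin{equation}\label{eq:hopf}
2\pi\chi(M)+\int_Mf^2\,dA\leq0 .
\end{equation}

A prime closed orbit is \emph{nondegenerate} if $1$ is not an eigenvalue of its linearized return map. The next lemma is a weak form of a result in \cite{Mir}.

\begin{Lemma}\label{lem:nondeg}
Let $\gamma$ be a prime closed orbit. There are arbitrarily $C^\infty$-small $1$-forms $\theta$ such that $\gamma$ is a nondegenerate orbit of $(g,\sigma+d\theta)$.
\end{Lemma}

\begin{proof}
Suppose that for each $t$ the opposite vector $-\gamma(t)$ also lies on $\gamma$, say at time $t'$. Then $t\mapsto t'$ is a reflection of the circle. It has a fixed point, which is absurd. So on some time interval the curve $\pi\circ\gamma$ meets itself only transversally. Hence there is a small disc through which it passes exactly once.

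In Fermi coordinates $(t,n)$ on this disc take $\theta=\frac12b(t)n^2dt$, cut off for $n$ away from $0$. Then $\gamma$ remains an orbit, and $\K$ changes along it by $\pm b(t)$. For a basis $y_1,y_2$ of solutions of \eqref{eq:jac}, the functions $y_1^2,y_1y_2,y_2^2$ are linearly independent on every interval. By variation of constants, the map from $b$ to the monodromy in $SL_2(\R)$ is therefore a submersion. The matrices of trace $2$ form a set with empty interior.
\end{proof}

\subsection{Holomorphic first integrals}

\begin{Def}
An invariant probability measure $\mu$ on $SM$ is \emph{balanced} if $\mu$ and $\m$ give the same integral to $\varphi(x)+\vartheta_x(v)$, for every function $\varphi$ and every $1$-form $\vartheta$ on $M$.
\end{Def}

Let $\mu$ be balanced. Write $\mu=u\,\m$ with a distribution $u$, and expand $u=\sum u_k$ with $Vu_k=iku_k$. Then $u_0=1$ and $u_{\pm1}=0$. Recall from \cite{GK} that $X_g=\eta_++\eta_-$, where $\eta_\pm$ shifts $k$ by $\pm1$ and $\eta_-$ is a Cauchy--Riemann operator on each mode. The equation $Xu=0$ reads
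\begin{equation}\label{eq:modes}
\eta_+u_{k-1}+\eta_-u_{k+1}+ikfu_k=0 .
\end{equation}
By induction and elliptic regularity every $u_k$ is smooth. Moreover $|u_k|\leq1$, since $u_k$ is a Fourier mode of the conditional probability measures on the fibres. Set
\[
Q=1+2\sum_{k\geq2}u_k .
\]
Then $\mathrm{Re}\,Q=u$, and $XQ=0$ by \eqref{eq:modes} and $u_{\pm1}=0$. On each fibre, $Q$ is the boundary value of a holomorphic function $Q_x$ on the unit disc with $Q_x(0)=1$. Its real part is a Poisson integral of a probability measure, so it is positive. Where $Q$ is smooth, $Q_x$ extends smoothly to the corresponding boundary arcs.

\begin{Lemma}\label{lem:wf}
Let $W=SM\setminus\supp\mu$.
\begin{enumerate}
\item $Q$ is smooth near every point whose orbit has conjugate points.
\item $Q$ is smooth on $W$, and there $h=\mathrm{Im}\,Q$ satisfies $Xh=0$ and $Vh<0$. In particular no orbit in $W$ has conjugate points.
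\end{enumerate}
\end{Lemma}

\begin{proof}
We follow \cite{BLP}. The modes of $Q$ are bounded and vanish for $k<0$. So after multiplication by a cut-off function, the Fourier transform of $Q$ decays rapidly as the frequency dual to $V$ tends to $-\infty$. This shows $\WF(Q)\subset\{\xi(V)\geq0\}$. Since $XQ=0$, the wave front set annihilates $X$ and is invariant under the flow. Thus every $\xi\in\WF(Q)$ gives a non-zero solution $y\geq0$ of \eqref{eq:jac} along the whole orbit. This proves (1).

On the invariant open set $W$ we have $Q=-\overline Q$, so $\WF(Q)=-\WF(Q)$ over $W$. A covector in it would give both $y\geq0$ and $y\leq0$. Hence $Q$ is smooth on $W$. The positive harmonic function $\mathrm{Re}\,Q_x$ vanishes on the arcs of $W$. By Hopf's boundary lemma its radial derivative is negative there, and by the Cauchy--Riemann equations this derivative is $Vh$. Finally, $Vh=dh(V)$ solves \eqref{eq:jac} and has no zeros.
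\end{proof}

\begin{Prop}\label{prop:conj}
Assume that the flow has conjugate points. Let $\mu$ be balanced and supported in the closure of the union of the nondegenerate closed orbits. Then $\mu=\m$.
\end{Prop}

\begin{proof}
Let $O\neq\emptyset$ be the open set of points whose orbits have conjugate points. By Lemma \ref{lem:wf}, $Q$ is smooth on $O$ and $O\subset\supp\mu$. So the nondegenerate closed orbits are dense in $O$. On such an orbit $dQ$ annihilates $X$ and is fixed by the return map, so it vanishes. Hence $Q$ is locally constant on $O$.

For $x\in\pi(O)$ the function $Q_x$ is constant on a boundary arc, so $Q_x\equiv1$. Thus all $u_k$ with $k\geq2$ vanish over the open set $\pi(O)$. By \eqref{eq:modes} we have $\eta_-u_2=0$, and unique continuation gives $u_2=0$. If $u_1=\dots=u_k=0$ with $k\geq2$, then $\eta_-u_{k+1}=0$, and again $u_{k+1}=0$. So $u=1$.
\end{proof}

\subsection{Closing above Ma\~n\'e's critical value}

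\begin{Prop}\label{prop:super}
Assume that $c(g,\sigma)<\frac12$. Let $W\subset SM$ be open and invariant, and let $h\in C^\infty(W)$ satisfy $Xh=0$ and $Vh<0$. Then the closed orbits are dense in $W$.
\end{Prop}

\begin{proof}
Recurrent points are dense, so it suffices to find closed orbits near a recurrent point $z_0\in W$. We may assume $h(z_0)=0$. Take a short arc through $\pi(z_0)$ which is transverse to $z_0$. Let $S$ be a small neighbourhood of $z_0$ in the preimage of this arc, with closure in $W$. It is transverse to $X$ and tangent to $V$. Choose a function $\ell$ on $S$ such that $\om|_S=d\ell\wedge dh$ and such that $\ell=0$ on the fibre through $z_0$. We use $(\ell,h)$ as coordinates on $S$.

Consider an orbit segment of duration $T>0$ which starts at $(0,h)$ and ends on $S$. Its holonomy preserves $h$ and the area. So it has the form
\[
(\ell,h)\mapsto(\ell+D(h),h),
\]
and the segment is closed if $D(h)=0$.

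\medskip
{\bf Step 1}: {\em There are $c_1,d_1>0$, independent of the segment, such that $|D'|\geq c_1$ whenever $|D|\leq d_1$.}

Let $y_1=Vh$, and let $y_2$ be the solution of \eqref{eq:jac} given by the covector $d\ell$ at the initial point. Then $y_2(0)=0$ and the Wronskian of $y_1,y_2$ is $\pm1$. At the end point the transported covector is $d\ell-D'dh$. Hence
\[
\frac{V\ell}{Vh}(D(h),h)-D'(h)=\frac{y_2(T)}{y_1(T)}=\pm\int_0^T\frac{dt}{y_1^2}.
\]
The duration $T$ is bounded below, and $y_1$ is bounded near $S$. So the integral is at least some constant $2c_1>0$. The first term is $O(|D|)$, because $V\ell$ vanishes on $\{\ell=0\}$.

\medskip
{\bf Step 2}: {\em We close the orbit.}

By recurrence there is a segment starting at $z_0$ for which $d=|D(0)|$ is as small as we like. Move $h$ away from $0$ in the direction in which $|D|$ decreases, and continue the segment by the implicit function theorem. This is possible as long as the duration $T(h)$ stays bounded. By Step 1 we then reach $D=0$ at some $|h|\leq d/c_1$.

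It remains to bound $T(h)$. Choose a primitive $\theta$ of $\sigma$ on $\widetilde M$ with $\|\theta\|_\infty<1$, and lift the segments. The form $\alpha+\pi^*\theta$ is a bounded primitive of $\om$. Its integral over a segment is at least $(1-\|\theta\|_\infty)T(h)$. The form $\om$ vanishes on the surface swept out by the segments. The two end points trace curves of bounded length, since $h$ and $D$ move monotonically. By Stokes' theorem the integral stays bounded, and so does $T(h)$.
\end{proof}

\section{Generic density of closed orbits}

We identify all unit tangent bundles with $Y=S_{g_0}M$ by scaling, and write $\alpha_0$ for the Liouville form of $g_0$. The system $p=(\rho,\theta)\in\PP$ has
\[
\alpha=\rho\alpha_0,\qquad\om_p=d(\rho\alpha_0+\pi^*\theta)+\pi^*\sigma_0 .
\]
Orient $Y$ by $\alpha_0\wedge d\alpha_0$. Then $\alpha\wedge\om_p>0$, and this volume form is proportional to $\m$. The form $\om_p$ is exact. On the torus this is our assumption, and otherwise it follows from the Gysin sequence. Let
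\[
\B=\{\varphi\alpha_0+\pi^*\vartheta\ |\ \varphi\in C^\infty(M),\ \vartheta\in\Omega^1(M)\}.
\]
Adding $d\beta$ to $\om_p$, for a small $\beta\in\B$, amounts to a small change of $p$ in $\PP$. The functions $\beta(X)$ with $\beta\in\B$ are exactly those in the definition of a balanced measure.

\begin{Prop}\label{prop:bal}
For all $p$ in a residual subset of $\PP$, there is a balanced measure in the closed convex hull $\mathcal K_p$ of the invariant probability measures on nondegenerate closed orbits.
\end{Prop}

\begin{proof}
For $\beta\in\B$ let $\mathcal U_\beta$ be the set of $p$ which have a nondegenerate closed orbit $\gamma$ with $\int_\gamma\beta>0$. This set is open. We claim that its closure contains every $p$ with $\int\beta\wedge\om_p>0$.

Write $\om_p=d\lambda$. Scaling $\rho$ replaces $\lambda$ by $\lambda+t\alpha$, and the $t$-derivative of $\int\lambda\wedge d\lambda$ is $2\int\alpha\wedge\om_p>0$. So after a small change of $p$ we may assume $\int\lambda\wedge d\lambda\neq0$. Since $\alpha,\beta\in\B$, the claim now follows from Theorem \ref{thm:def} and Lemma \ref{lem:nondeg}.

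Hence the union of $\mathcal U_\beta$ with the interior of $\{p\ |\ \int\beta\wedge\om_p\leq0\}$ is open and dense. Let $p$ lie in this union for all $\beta$ in a countable $C^0$-dense subset of $\B$. Taking $\beta$ close to $\alpha$ shows that $\mathcal K_p\neq\emptyset$.

Suppose that $\mathcal K_p$ contains no balanced measure. By the Hahn--Banach theorem there is $\beta\in\B$ with
\[
\max_{\mu\in\mathcal K_p}\int\beta(X)\,d\mu<\int\beta(X)\,d\m .
\]
After subtracting a multiple of $\alpha$, we may assume that the left side is negative and the right side is positive. We may then take $\beta$ in the countable subset. Positivity of the right side means $\int\beta\wedge\om_p>0$. So $p\in\mathcal U_\beta$, which contradicts the negativity of the left side.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Let $\mathcal N\subset\PP$ be the closed set of systems without conjugate points. Its boundary is nowhere dense. Let $p$ belong to the residual set of Proposition \ref{prop:bal}, and not to the boundary of $\mathcal N$. Let $\mu\in\mathcal K_p$ be balanced. Its support lies in the closure of the union of the nondegenerate closed orbits.

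If $p\notin\mathcal N$, then $\mu=\m$ by Proposition \ref{prop:conj}. So the closed orbits are equidistributed, and in particular dense. This proves (2), and it proves (1) in this case.

Otherwise $p$ lies in the interior of $\mathcal N$. By \eqref{eq:hopf} this is impossible on the sphere. It is also impossible on the torus, where \eqref{eq:hopf} would force $f=0$ for an open set of systems. The systems $(s\rho,\theta)$ have no conjugate points for $s$ near $1$. So Lemma \ref{lem:app} below gives $c(g,\sigma)<\frac12$. This proves (3).

Finally, in this case the closed orbits are dense in $SM\setminus\supp\mu$, by Lemma \ref{lem:wf} (2) and Proposition \ref{prop:super}. Their closure also contains $\supp\mu$. This completes the proof of (1).
\end{proof}

\begin{Rmk}
The assumption on the torus is used only to make $\om_p$ exact, so that Theorem \ref{thm:def} applies. Section \ref{sec:meas} does not need it.
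\end{Rmk}

\appendix

\section{Conjugate points below Ma\~n\'e's critical value}

For exact fields the following lemma is contained in Contreras \cite[Theorem E]{Con}. We adapt his argument, which rests on Struwe's monotonicity method \cite{Str}, to arbitrary fields.

\begin{Lemma}\label{lem:app}
Let $M$ have genus at least two. For almost every $s>0$ with $s^2/2<c(g,\sigma)$, the flow at speed $s$ has conjugate points.
\end{Lemma}

\begin{proof}
Fix $0<s_1<s_2<\sqrt{2c(g,\sigma)}$ and a point $x\in\widetilde M$. Choose a primitive $\theta$ of $\sigma$ on $\widetilde M$ which vanishes at $x$. For a point $y\neq x$, consider on the Hilbert manifold of $H^1$-paths $\gamma:[0,1]\to\widetilde M$ from $x$ to $y$ the functionals
\[
\A_s(\gamma)=s\,l(\gamma)+\int_\gamma\theta,\qquad l(\gamma)=\|\dot\gamma\|_{L^2},\qquad s\in[s_1,s_2].
\]
The critical points of $\A_s$ are the orbit segments of speed $s$, reparametrized on $[0,1]$. The Palais--Smale condition holds on the sets where $l$ is bounded.

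\medskip
{\bf Step 1}: {\em Mountain pass geometry.}

Choose $\epsilon>0$ with $|\theta|\leq s_1/2$ on the ball of radius $\epsilon$ about $x$. Then $\A_s\geq s_1\epsilon/2$ on $\{l=\epsilon\}$. Take $y$ so close to $x$ that the short geodesic $\gamma_0$ has $l(\gamma_0)<\epsilon$ and $\A_{s_2}(\gamma_0)<s_1\epsilon/4$.

By the Lagrangian description of the critical value \cite{CIPP,BP}, there is a loop in $\widetilde M$ on which $s_2\cdot\mathrm{length}+\int\theta$ is negative. Going around it many times, we obtain a path $\gamma_1$ with $l(\gamma_1)>\epsilon$ and $\A_{s_2}(\gamma_1)<0$. Let $b(s)\geq s_1\epsilon/2$ be the min-max value of $\A_s$ over all arcs from $\gamma_0$ to $\gamma_1$. It is non-decreasing in $s$, and hence differentiable almost everywhere.

\medskip
{\bf Step 2}: {\em A bound on $l$.}

Let $s\in(s_1,s_2)$ be a point of differentiability, and let $\epsilon_n\downarrow0$. There are arcs $I_n$ on which $\A_{s+\epsilon_n}\leq b(s)+C\epsilon_n$. Now $\A_{s+\epsilon_n}-\A_s=\epsilon_nl$. So on $I_n$ we have $\A_s\leq b(s)+C\epsilon_n$, and we have $l\leq C+1$ wherever $\A_s\geq b(s)-\epsilon_n$.

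\medskip
{\bf Step 3}: {\em There are conjugate points at speed $s$.}

Suppose not. The Hessian of $\A_s$ at a critical point is a sum of two terms. One is a positive multiple of the index form of the normal component of the variation. The other is a positive multiple of the variance of the first variation of the speed. So the Hessian is positive definite, and every critical point is a nondegenerate local minimum.

Only finitely many critical points satisfy $l\leq C+2$ and $\A_s=b(s)$. Each of them has a neighbourhood which does not contain $\gamma_0$ and on whose boundary $\A_s$ exceeds $b(s)$ by a fixed amount. For large $n$, an arc starting at $\gamma_0$ on which $\A_s\leq b(s)+C\epsilon_n$ cannot enter these neighbourhoods. Outside them the gradient is bounded away from zero on $\{l\leq C+2\}$ near the level $b(s)$.

Apply to $I_n$, for time one, the negative gradient flow, truncated to speed at most one and cut off so as to fix $\gamma_0$ and $\gamma_1$. This changes $l$ by at most $1$. A point which stays above the level $b(s)-\epsilon_n$ therefore loses an amount of action independent of $n$. For large $n$ the resulting arc lies below the level $b(s)$, which is a contradiction.
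\end{proof}

\end{document}
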